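\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\PP}{\mathbf P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\aaa}{\mathfrak a}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ein}{Ein}
\begin{document}
\title{Growth of discontinuous groups and pseudo-Riemannian space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

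\begin{abstract}
Let $\Gamma$ be a discrete subgroup of a semisimple Lie group $G$ acting properly on $G/H$. We bound the growth indicator of $\Gamma$ by an explicit function which depends only on $G/H$. For the pseudo-hyperbolic space $\HH^{p,q}$, the critical exponent is at most $p+q-1$. When $p\ge3$, a sharp group which reaches this value defines a standard compact quotient, and such a group exists exactly in the signatures of Kobayashi's space form conjecture. We deduce that $L^2(\Gamma\backslash G)$ is tempered for every discontinuous group of $\HH^{p,q}$ when $q\ge2$ and $(p,q)\ne(4,2)$.
\end{abstract}

\noindent\textit{Key words and phrases:} proper actions, growth indicator, Anosov subgroups, entropy rigidity, tempered representations

\section{Introduction}

A discrete group of isometries of the real hyperbolic space $\HH^p$ has critical exponent at most $p-1$. If it is convex cocompact, equality holds exactly when it is cocompact (Sullivan \cite{Su}, Tukia \cite{Tu}).

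We look for the analogue of this theorem when a discrete subgroup $\Gamma$ of a semisimple group $G$ acts properly on a homogeneous space $G/H$ with $H$ noncompact. The criterion of Benoist \cite{Be96} and Kobayashi \cite{Ko96} says which directions of the Weyl chamber $\Gamma$ must avoid. It does not say how many elements $\Gamma$ may have in the other directions. We therefore ask: \textsl{How fast can a discontinuous group for $G/H$ grow? Which groups grow fastest?}

The main example is the pseudo-hyperbolic space $\HH^{p,q}$, with $G=SO_0(p,q+1)$. Kobayashi's space form conjecture predicts that, for $p,q\geq1$, it has a compact quotient only when
\begin{equation}\label{list}
(p,q)=(2n,1),\quad(4n,3)\quad\text{or}\quad(8,7).
\end{equation}
In these signatures there are \emph{standard} compact quotients, given by uniform lattices of reductive subgroups acting properly and cocompactly (see \cite{KY}). Kassel and Tholozan \cite{KT} proved that every cocompact $\Gamma$ is \emph{sharp}, a condition which here takes the place of convex cocompactness. Many signatures were excluded by Kassel, Morita and Tholozan \cite{KMT}, and the signature $(4,2)$ by Li and Riestenberg \cite{LR}.

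We answer the first question by a bound on Quint's growth indicator $\psi_\Gamma$, valid for every unimodular closed subgroup $H$ and every discontinuous group (Theorem \ref{thm:GH}). We answer both questions for $\HH^{p,q}$ (Theorem \ref{thm:X}). The critical exponent, suitably normalized, is at most $p+q-1$. For $p\ge3$ and $\Gamma$ sharp, $\psi_\Gamma$ touches our bound exactly when the quotient is compact, and the exponent $p+q-1$ is reached only by standard compact quotients. The signatures where it is reached are exactly those of \eqref{list}. We do not prove the space form conjecture. Our theorem shows that a counterexample would have critical exponent strictly less than $p+q-1$.

Let us compare with earlier work. Quint's gap for subgroups of infinite covolume \cite{Qu03} gives here a bound of order $pq$. Wolf and Zhang \cite{WZ} obtain $\psi_\Gamma\le\rho$ when the limit cone avoids two walls not exchanged by the opposition involution. One wall is not enough in general, by the examples of Fr\k{a}czyk and Oh \cite{FO}. Sharpness for $\HH^{p,q}$ keeps the limit cone away from one wall, and mere properness from none. Entropy rigidity is known for Hitchin representations \cite{PS} and for irreducible Anosov groups with Lipschitz limit set \cite{PSW,KZ}. In \cite{PS,PSW} the exponent of a Jacobian is shown to equal $1$, and our function $\lambda$ plays the same role, with no regularity assumption on the limit set. The strict inequality for non-conformal groups is analogous to the dimension gap of Morris and Sert \cite{MS}.

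\medskip

Chapter \ref{sec:prelim} relates counting to temperedness. In Chapter \ref{sec:GH} we prove the general bound by packing translates of a compact set into a region of $G/H$ which moves to infinity. Chapter \ref{sec:X}, the main one, treats $\HH^{p,q}$. Chapter \ref{sec:appl} gives the consequences for $L^2(\Gamma\backslash G)$.

\section{Preliminary results}\label{sec:prelim}

In this chapter we fix notation and record two known lemmas.

\subsection{Growth indicator}

Let $G$ be a connected linear semisimple Lie group, $G=K(\exp\aaa^+)K$ a Cartan decomposition and $\mu\colon G\to\aaa^+$ the Cartan projection. We fix a Euclidean norm on $\aaa$ invariant under the Weyl group $W$, and set $G_s:=\{g:\|\mu(g)\|\le s\}$. Let $\rho$ be the half sum of the positive roots, with multiplicities. For $Y\in\aaa$, let $Y^+$ be its $W$-conjugate in $\aaa^+$.

The growth indicator \cite{Qu02} of a discrete subgroup $\Gamma$ is
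\[
\psi_\Gamma(Y):=\lim_{\varepsilon\to0}\ \limsup_{t\to\infty}\ \frac1t\log\#\{\gamma\in\Gamma:\|\mu(\gamma)-tY^+\|\le\varepsilon t\}.
\]
For a function $\varphi\ge0$ on $\Gamma$, we set
\[
\delta(\varphi):=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}e^{-s\varphi(\gamma)}<\infty\Big\}.
\]

\begin{lemma}\label{lem:unif}
Let $\varphi$ be continuous and positively homogeneous on $\aaa^+$, with $\psi_\Gamma\le\varphi$. For all $a,\varepsilon>0$ there is $M>0$ such that
\[
\#\{\gamma\in\Gamma:\|\mu(\gamma)-Y\|\le a\}\le M e^{\varphi(Y)+\varepsilon\|Y\|}\quad\text{for all }Y\in\aaa^+.
\]
If moreover $\varphi>0$ on $\aaa^+\smallsetminus\{0\}$, then $\delta(\varphi\circ\mu)\le1$.
\end{lemma}

\begin{proof}
By definition of $\psi_\Gamma$, the inequality holds on a conical neighborhood of each ray of $\aaa^+$. Finitely many such cones cover $\aaa^+$. The last assertion follows by summing over a net of $\aaa^+$.
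\end{proof}

\subsection{Temperedness of $L^2(\Gamma\backslash G)$}

The next lemma is the easy half of a criterion of Edwards--Oh \cite{EO} and Lutsko--Weich--Wolf \cite{LWW}, who also prove the converse.

\begin{lemma}\label{lem:temp}
If $\psi_\Gamma\le\rho$ on $\aaa^+$, then $L^2(\Gamma\backslash G)$ is tempered.
\end{lemma}

\begin{proof}
By Cowling, Haagerup and Howe \cite{CHH}, a unitary representation of $G$ is tempered if the coefficients of a dense subspace lie in $L^{2+\varepsilon}(G)$ for all $\varepsilon>0$. A coefficient of two functions in $C_c(\Gamma\backslash G)$ is bounded by a multiple of one of the $K$-biinvariant functions
\[
c_s(g):=\sum_{\gamma\in\Gamma}\vol(\gamma G_s\cap G_sg).
\]
Let $Y\in\aaa^+$ and $E_Y:=\{g:\|\mu(g)-Y\|\le1\}\subset Ke^YG_1$. On $E_Y$ we have $c_{s+1}\ge c_s(e^Y)$, and $\vol(E_Y)\ge c\,e^{2\rho(Y)}$ for a constant $c>0$. Each term of $c_{s+1}$ has integral $\vol(G_{s+1})^2$ over $G$, and vanishes on $E_Y$ unless $\|\mu(\gamma)-Y\|\le2s+3$. Integrating over $E_Y$ and using Lemma \ref{lem:unif}, we get $c_s(e^Y)\le M_\varepsilon e^{-\rho(Y)+\varepsilon\|Y\|}$ for all $\varepsilon>0$. This gives the required integrability.
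\end{proof}

\section{Discontinuous groups for $G/H$}\label{sec:GH}

In this chapter $H$ is any unimodular closed subgroup of $G$. We write $\vol$ for an invariant Radon measure on $G/H$, and $x_0:=eH$.

\subsection{Function $\rho_V$ and limit algebras}

If $Y$ acts on a vector space $V$ with real eigenvalues, let $\rho_V(Y)$ be the sum of its positive eigenvalues, with multiplicities. Thus
\begin{equation}\label{eq:trace}
\rho_V(Y)-\rho_V(-Y)=\tr_VY.
\end{equation}
Benoist and Kobayashi \cite{BK} introduced this function to measure the overlap $e^YC\cap C$ of a compact set. They used limit algebras in \cite{BK4}.

For $Z\in\aaa$, the \emph{limit algebra} is
\[
\h_Z:=\lim_{t\to+\infty}\Ad(e^{tZ})\h .
\]
It is spanned by the top components of the elements of $\h$ in the eigenspace decomposition of $\ad Z$. It is stable under $\ad Z$, and under $\ad T$ for all $T\in\aaa\cap\h$.

\subsection{Bound for $\psi_\Gamma$}

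\begin{theorem}\label{thm:GH}
Let $\Gamma$ be a discrete subgroup of $G$ acting properly on $G/H$. Let $Y=T+Z$ with $T\in\aaa\cap\h$ and $Z\in\aaa$. Then
\[
\psi_\Gamma(Y)\le\rho_{\g/\h_Z}(-Y).
\]
\end{theorem}

\begin{remark}
The function $\psi_\Gamma$ is $W$-invariant. One may therefore minimize the right-hand side over the orbit $WY$, over the decompositions, and over the conjugates of $H$. For $H=\{e\}$ one recovers $\psi_\Gamma\le2\rho$.
\end{remark}

Choose a complement $\m$ of $\h_Z$ in $\g$ stable under $\ad T$ and $\ad Z$. The top component of a nonzero element of $\m\cap\h$ would lie in $\m\cap\h_Z$. Hence $\g=\m\oplus\h$. Since $e^T$ fixes $x_0$ and preserves the volume,
\begin{equation}\label{eq:trT}
\tr_\m T=0 .
\end{equation}
Set $x_t:=e^{tY}x_0=e^{tZ}x_0$. We need two volume estimates, proved in Section \ref{sec:vol}.

\begin{proposition}\label{prop:vol}
There are constants $c,M,\kappa,s_0>0$ such that, for all $s,t\ge0$,\\
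$a)$ $\vol(G_sx_t)\le Me^{\kappa s}e^{-t\tr_\m Z}$,\\
$b)$ $\vol(e^{tY}G_{s_0}x_0\cap G_{s_0}x_t)\ge c\,e^{-t\rho_\m(Y)}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:GH}]
The set $C:=G_{s_0}x_0$ is compact and $K$-invariant. By properness, a point of $G/H$ lies in at most $N:=\#\{\gamma:\gamma C\cap C\ne\emptyset\}$ of the sets $\gamma C$.

Let $\Gamma_t$ be the set of $\gamma\in\Gamma$ with $\|\mu(\gamma)-tY^+\|\le\varepsilon t$. Such an element can be written $\gamma=ge^{tY}k$ with $g\in G_{\varepsilon t}$ and $k\in K$. Then
\[
\gamma C\cap G_{s_0+\varepsilon t}\,x_t\supset g\,(e^{tY}C\cap G_{s_0}x_t).
\]
Summing the volumes over $\Gamma_t$, we get
\[
\#\Gamma_t\cdot c\,e^{-t\rho_\m(Y)}\le NMe^{\kappa(s_0+\varepsilon t)}e^{-t\tr_\m Z}.
\]
By \eqref{eq:trace} and \eqref{eq:trT}, $\rho_\m(Y)-\tr_\m Z=\rho_\m(-Y)=\rho_{\g/\h_Z}(-Y)$. We let $t\to\infty$, and then $\varepsilon\to0$.
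\end{proof}

\subsection{Volume near the point $x_t$}\label{sec:vol}

\begin{proof}[Proof of Proposition \ref{prop:vol}]
Let $B$ be a closed cube centered at $0$ in $\m$, for an eigenbasis of $\ad Y$. We take it so small that $\xi\mapsto e^\xi x_0$ is a diffeomorphism near $B$, and we choose $s_0$ with $\exp B\subset G_{s_0}$.

\emph{Upper bound.} The algebras $\h_t:=\Ad(e^{tZ})\h$, together with $\h_\infty:=\h_Z$, form a compact family of complements of $\m$. By the inverse function theorem with parameters, there is a neighborhood $U$ of $e$ contained in $\exp(B)\exp(\h_t)$ for all $t\geq0$. As $\exp\h_t$ fixes $x_t$, we get $Ux_t\subset\exp(B)x_t$.

Identify the tangent space at $x_t$ with $\g/\h_t\simeq\m$. The element $e^{tZ}$ preserves the volume, and maps the tangent space at $x_0$ to the one at $x_t$ by $\Ad(e^{tZ})$. So the invariant volume at $x_t$ is $e^{-t\tr_\m Z}$ times a fixed Lebesgue measure on $\m$. The differential of $\xi\mapsto e^\xi x_t$ at $\xi\in B$, translated back to $x_t$, is the composition of $(1-e^{-\ad\xi})/\ad\xi$ with the projection on $\m$ along $\h_t$. It is bounded uniformly in $\xi$ and $t$. Hence $\vol(Ux_t)\le M_0e^{-t\tr_\m Z}$.

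The Haar measure of $G_s$ grows at most exponentially, so $G_s$ is covered by $O(e^{\kappa s})$ left translates of $U$. This proves $a)$.

\emph{Lower bound.} This is the computation of \cite[Sections 3.4 and 4.4]{BK}. The set $B_t:=B\cap\Ad(e^{-tY})B$ has Lebesgue measure $e^{-t\rho_\m(Y)}$ times that of $B$. So $\exp(B_t)x_0$ has volume at least $c\,e^{-t\rho_\m(Y)}$. It is contained in $G_{s_0}x_0$, and its image by $e^{tY}$ is contained in $\exp(B)x_t\subset G_{s_0}x_t$.
\end{proof}

\section{Discontinuous groups for $\HH^{p,q}$}\label{sec:X}

In this chapter $p>q\ge1$. We set
\[
r:=q+1,\qquad D:=p+q-1 .
\]
When $p\le q$, all discontinuous groups are finite \cite{Wo}.

\subsection{Bound for the critical exponent and case of equality}

We write $x=(u,w,v)\in\R^r\times\R^{p-r}\times\R^r$, with Euclidean norm $|x|$, and we use the quadratic form $b(x):=|w|^2-2\,u\cdot v$ of signature $(p,r)$. Let $G:=SO_0(b)$ and $X:=\HH^{p,q}=\{b=-1\}$. An element $Y=(y_1,\dots,y_r)$ of $\aaa$ acts by $e^Yx=(e^{y_i}u_i,\,w,\,e^{-y_i}v_i)$.

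For $g\in G$, let $\mu_1(g)\ge\dots\ge\mu_r(g)\ge0$ be the logarithms of the $r$ largest singular values. We introduce three functions on $G$:
\[
\lambda:=\mu_1+\dots+\mu_q+(p-1)\mu_r,\qquad
\omega:=\frac{\mu_1+\dots+\mu_r}{r},\qquad
\theta:=\omega-\mu_r .
\]
We write $\lambda(Y)$ for $\lambda(e^Y)$. The function $\theta\ge0$ measures the defect of conformality, and
\begin{equation}\label{eq:lo}
D\omega=\lambda+(p-2)\theta .
\end{equation}

A subgroup $\Gamma$ is \emph{sharp} if it is finitely generated and $\mu_r(\gamma)\ge c|\gamma|-c'$ for some $c,c'>0$, where $|\gamma|$ is the word length. Groups acting properly and cocompactly on $X$ are sharp \cite[Theorem 1.5]{KT}. We call a compact quotient $\Gamma\backslash X$ \emph{standard} if a subgroup of finite index in $\Gamma$ is a uniform lattice in a connected reductive subgroup acting properly on $X$.

\begin{theorem}\label{thm:X}
Let $\Gamma$ be a discrete subgroup of $G$ acting properly on $\HH^{p,q}$.\\
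$a)$ One has $\psi_\Gamma\le\lambda$, $\ \delta(\lambda)\le1$ and $\delta(\omega)\le p+q-1$.

Assume moreover that $p\ge3$ and that $\Gamma$ is sharp.\\
$b)$ One has $\delta(\lambda)=1$ if and only if $\Gamma\backslash\HH^{p,q}$ is compact.\\
$c)$ If $\delta(\omega)=p+q-1$, then $\Gamma\backslash\HH^{p,q}$ is a standard compact quotient and $(p,q)$ is in the list \eqref{list}. Conversely, this value is reached in each signature of the list.
\end{theorem}

\begin{remark}
Normalize the metric of $G/K$ so that $g$ moves the base point by $(\frac1r\sum\mu_i(g)^2)^{1/2}$. This is at least $\omega(g)$, with equality when $\theta(g)=0$. So $a)$ and $c)$ also hold for the Riemannian critical exponent in place of $\delta(\omega)$.
\end{remark}

Parts $b)$ and $c)$ will follow from the next three statements. In all of them $p\ge3$ and $\Gamma$ is sharp. For a function $\varphi$ we write $S_n(\varphi):=\sum_{|\gamma|=n}e^{-\varphi(\gamma)}$.

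\begin{lemma}\label{lem:gap}
Let $\varphi=\lambda$ or $\varphi=D\omega$. If $S_n(\varphi)\to0$, then $\delta(\varphi)<1$.
\end{lemma}

\begin{proposition}\label{prop:div}
The quotient $\Gamma\backslash X$ is compact if and only if $\sum_{\gamma}e^{-\lambda(\gamma)}=\infty$.
\end{proposition}

\begin{proposition}\label{prop:conf}
Assume that $\Gamma\backslash X$ is compact.\\
$a)$ If $\theta$ is unbounded on $\Gamma$, then $S_n(D\omega)\to0$.\\
$b)$ If $\theta$ is bounded on $\Gamma$, then the quotient is standard and $(p,q)$ is in the list \eqref{list}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:X}]
$a)$ Let $e,f$ be the basis vectors for the coordinates $u_r,v_r$, and let $E:=\langle e,f\rangle^\perp$. Take $x_0:=(e+f)/\sqrt2$. Under the identification $\g=\Lambda^2\R^{p+r}$, its stabilizer has Lie algebra $\h=\Lambda^2(E\oplus\R(e-f))$.

Let $y_1\ge\dots\ge y_q\ge y_r>0$, and write $Y=T+Z$ with $Z=(0,\dots,0,y_r)$. Then $T\in\h$, and
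\[
\h_Z=\Lambda^2(E\oplus\R e),\qquad\g/\h_Z\simeq f\wedge(E\oplus\R e).
\]
The eigenvalues of $-Y$ on $\g/\h_Z$ are $0$, the numbers $y_r\pm y_i$ for $i\le q$, and $y_r$ with multiplicity $p-r$. The positive ones add up to
\[
\sum_{i\le q}(y_r+y_i)+(p-r)y_r=\lambda(Y).
\]
If $y_r=0$, then $\h_Z=\h$ and $\rho_{\g/\h}(-Y)=y_1+\dots+y_q=\lambda(Y)$. The case $y_r<0$, which occurs in $\aaa^+$ when $p=r$, is obtained by exchanging $e$ and $f$. So Theorem \ref{thm:GH} gives $\psi_\Gamma\le\lambda$. The bounds on the exponents follow from Lemma \ref{lem:unif} and \eqref{eq:lo}.

$b)$ Combine $a)$, Lemma \ref{lem:gap} and Proposition \ref{prop:div}.

$c)$ If $\delta(\omega)=D$, then $\delta(\lambda)=1$ by \eqref{eq:lo}, so the quotient is compact. By Lemma \ref{lem:gap} and Proposition \ref{prop:conf}.$a$, the function $\theta$ is bounded on $\Gamma$, and Proposition \ref{prop:conf}.$b$ applies.

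Conversely, in the signatures \eqref{list}, the groups $SU(n,1)$, $Sp(n,1)$ and $Spin(8,1)$ act properly and cocompactly on $X$ \cite{KY}. Each has a single positive restricted weight in $\R^{p+r}$, so $\theta$ is bounded on it. By $b)$ and \eqref{eq:lo}, their uniform lattices satisfy $\delta(\omega)=D$.
\end{proof}

\subsection{Sharp groups}

For the rest of this chapter $p\geq3$ and $\Gamma$ is an infinite sharp subgroup. Let $K'\simeq O(p)\times O(r)$ be the group preserving both $b$ and $|\cdot|$. For each $\gamma$ we fix a decomposition
\[
\gamma=k_\gamma\,e^{(\mu_1(\gamma),\dots,\mu_r(\gamma))}\,l_\gamma,\qquad k_\gamma,l_\gamma\in K'.
\]
Let $V^+:=\{w=0,v=0\}$ and $V^-:=\{u=0,w=0\}$, so that $(V^-)^\perp=\{u=0\}$. The isotropic $r$-plane $V_\gamma:=k_\gamma V^+$ does not depend on the decomposition when $\mu_r(\gamma)>0$, and then $V_{\gamma^{-1}}=l_\gamma^{-1}V^-$.

Sharpness says that the $r$-th singular value gap grows linearly, that is, $\Gamma$ is Anosov. We use this through the following fact.

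\begin{fact}[\cite{KLP,GGKW,BPS}]\label{fact:anosov}
The group $\Gamma$ is word hyperbolic. The map $\gamma\mapsto V_\gamma$ extends continuously to $\Gamma\cup\partial\Gamma$. The boundary map $\xi\mapsto V_\xi$ is equivariant, and $V_\xi\cap V_\eta^\perp=0$ for $\xi\ne\eta$.
\end{fact}

It implies that for each $a\ge0$ there is $M_a$ such that
\begin{equation}\label{eq:add}
|\gamma\gamma'|\ge|\gamma|+|\gamma'|-a\quad\Longrightarrow\quad
\omega(\gamma\gamma')\ge\omega(\gamma)+\omega(\gamma')-M_a .
\end{equation}
This is clear if $\gamma$ or $\gamma'$ stays in a finite set. If both are long, the Gromov product of $\gamma^{-1}$ and $\gamma'$ is at most $a/2$, so by compactness $V_{\gamma'}$ is uniformly transverse to $V_{\gamma^{-1}}^\perp$. The determinant of $u\colon l_\gamma k_{\gamma'}V^+\to\R^r$ is then bounded away from $0$, and $\|\Lambda^r(\gamma\gamma')\|\ge c\,\|\Lambda^r\gamma\|\,\|\Lambda^r\gamma'\|$.

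\begin{proof}[Proof of Lemma \ref{lem:gap}]
We have $\lambda(\gamma)=(p-1)r\,\omega(\gamma)-(p-2)\log\|\Lambda^q\gamma\|$, and the norm is submultiplicative. So, by \eqref{eq:add}, in both cases $\varphi(\gamma\gamma')\ge\varphi(\gamma)+\varphi(\gamma')-M$ when $|\gamma\gamma'|=|\gamma|+|\gamma'|$. Hence $S_{n+n'}\le e^MS_nS_{n'}$. If $S_n$ tends to $0$, it does so exponentially fast. Since $\varphi(\gamma)=O(|\gamma|)$, the series $\sum e^{-s\varphi(\gamma)}$ converges for some $s<1$.
\end{proof}

\subsection{Volume in the Einstein universe}

Let $\Ein$ be the space of isotropic lines. It has dimension $D$. Let $\sigma$ be its $K'$-invariant probability measure. The action of $G$ is conformal, and the Jacobian of $g$ at $[x]$ is $(|x|/|gx|)^D$.

The open set $\{u_r\ne0\}$ has coordinates $(u_1,\dots,u_q,w,v_1,\dots,v_q)$, obtained by normalizing $u_r=1$. In this chart we consider
\[
\Sigma:=\{u_1=\dots=u_q=0\}\simeq\R^{p-1}.
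\]

\begin{lemma}\label{lem:ein}
Let $O$ be an open subset of $\Ein$ meeting $\Sigma$. There is $c>0$ such that $\sigma(e^YO)\ge c\,e^{-\lambda(Y)}$ for all $y_1\ge\dots\ge y_r\ge0$.
\end{lemma}

\begin{proof}
The set $O$ contains the product of a cube $\{|u_i|\le\eta\}$ by a box in the other coordinates. The part of this product where $|u_i|\le\eta e^{y_r-y_i}$ for all $i\le q$ has measure at least $c\prod_{i\le q}e^{y_r-y_i}$. On this part $|e^Yx|\le Me^{y_r}|x|$, so the Jacobian of $e^Y$ is at least $M^{-D}e^{-Dy_r}$. Finally, $Dy_r+\sum_{i\le q}(y_i-y_r)=\lambda(Y)$.
\end{proof}

The projective spaces $\PP(V_\xi)$, $\xi\in\partial\Gamma$, are pairwise disjoint. Their union $\Lambda$ is a compact subset of $\Ein$, with a continuous equivariant projection $\pi\colon\Lambda\to\partial\Gamma$.

The group $\Gamma$ acts properly on $\Omega:=\Ein\smallsetminus\Lambda$, the domain of Guichard and Wienhard \cite{GW}. Indeed, suppose that $\gamma_n\to\xi$, $\gamma_n^{-1}\to\eta$ and $[x_n]\to[x]\in\Omega$. The isotropic vectors of $V_\eta^\perp$ lie in $V_\eta$, so $x\notin V_\eta^\perp$, and $[\gamma_nx_n]$ accumulates only on $\PP(V_\xi)$.

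\subsection{Divergence of $\sum e^{-\lambda}$}

We prove a more precise form of Proposition \ref{prop:div}.

\begin{proposition}\label{prop:div2}
The following are equivalent:\\
$(i)$ $\Gamma\backslash X$ is compact,\\
$(ii)$ $\sum_\gamma e^{-\lambda(\gamma)}=\infty$,\\
$(iii)$ $\partial\Gamma$ is homeomorphic to $S^{p-1}$ and $\Lambda=\Ein$.
\end{proposition}

\begin{proof}
$(i)\Rightarrow(ii)$ Let $C$ be a $K'$-invariant compact set with $\Gamma C=X$, and let $X_R:=\{x\in X:|x|\le R\}$. For large $R$ one has $\vol(X_R)\ge cR^D$. The map $u\colon X\to\R^r$ is a submersion which does not vanish. So $|u|\ge\eta>0$ on $C$, and the image by $u$ of the volume of $C$ has bounded density.

If $x\in C$ and $\gamma x\in X_R$, the coordinates of $l_\gamma x\in C$ satisfy $|u_i|\le Re^{-\mu_i(\gamma)}$ for all $i$. Hence $\gamma C\cap X_R$ is empty unless $e^{\mu_r(\gamma)}\le R/\eta$, and its volume is at most $MR^re^{-r\omega(\gamma)}$. These sets cover $X_R$. As $r\omega=\lambda-(p-2)\mu_r$ and $D=r+p-2$, we get
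\[
\frac cM\le\sum_{e^{\mu_r(\gamma)}\le R/\eta}e^{-\lambda(\gamma)}\Big(\frac{e^{\mu_r(\gamma)}}{R}\Big)^{p-2}.
\]
If the series in $(ii)$ converged, the right-hand side would tend to $0$ as $R\to\infty$, by dominated convergence.

$(ii)\Rightarrow(iii)$ Let $\mathcal L\subset K'$ be the compact set of cluster values of $l_\gamma$ as $\gamma\to\infty$. Suppose that $l^{-1}\Sigma$ meets $\Omega$ for every $l\in\mathcal L$. By compactness, there are a compact set $C\subset\Omega$ and finitely many open sets $O_j$ meeting $\Sigma$ such that, for all but finitely many $\gamma$, the set $l_\gamma C$ contains some $O_j$. Lemma \ref{lem:ein} gives $\sigma(\gamma C)\ge c\,e^{-\lambda(\gamma)}$. The sets $\gamma C$ have bounded overlap, which contradicts $(ii)$.

So $l^{-1}\Sigma\subset\Lambda$ for some $l\in\mathcal L$. We have $l^{-1}V^-=V_\eta$ for some $\eta\in\partial\Gamma$, and $\PP(V_\eta)$ misses $l^{-1}\Sigma$. For $\xi\ne\eta$, transversality says that $u\colon lV_\xi\to\R^r$ is bijective. So $\PP(V_\xi)$ meets $l^{-1}\Sigma$ in exactly one point, which depends continuously on $\xi$. Thus $\pi$ is a homeomorphism from $l^{-1}\Sigma$ onto $\partial\Gamma\smallsetminus\{\eta\}$, and $\partial\Gamma\simeq S^{p-1}$.

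In an orthogonal splitting $\R^p\oplus\R^r$ into definite subspaces, $V_\xi$ is the graph of an isometric embedding $A_\xi\colon\R^r\to\R^p$. For a unit vector $z\in\R^r$, the map
\begin{equation}\label{eq:slice}
\partial\Gamma\to S^{p-1},\qquad\xi\mapsto A_\xi z
\end{equation}
is continuous and injective. By invariance of domain it is a homeomorphism. Therefore $\Lambda=\Ein$.

$(iii)\Rightarrow(i)$ The virtual cohomological dimension of $\Gamma$ is $\dim\partial\Gamma+1=p$ by \cite{BM}. By \cite[Corollary 5.5]{Ko89}, a discontinuous group for a reductive space $G/H$ is cocompact if this dimension equals $\dim G/K-\dim H/K_H$, where $K_H$ is maximal compact in $H$. Here this number is $pr-pq=p$.
\end{proof}

\subsection{Groups with unbounded $\theta$}

In this section $\Gamma\backslash X$ is compact, and we prove Proposition \ref{prop:conf}.$a$ in three steps. By Proposition \ref{prop:div2}, $\nu:=\pi_*\sigma$ is a probability measure on $\partial\Gamma$. Given $R>0$, the \emph{shadow} $\mathcal O(\gamma)$ is the set of $\xi\in\partial\Gamma$ such that some geodesic ray from $e$ to $\xi$ passes within distance $R$ of $\gamma$.

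The first step is a shadow lemma.

\begin{lemma}\label{lem:shadow}
For $R$ large, there is $c>0$ such that $\nu(\mathcal O(\gamma))\ge c\,e^{-\lambda(\gamma)}$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Let $O$ be an open set meeting $\Sigma$ whose closure misses $\PP(V^-)$. If $\xi\notin\mathcal O(\gamma)$, the geodesics from $\gamma^{-1}$ to $\gamma^{-1}\xi$ avoid the ball of radius $R$ around $e$. For $R$ large, these two points are therefore uniformly close in $\Gamma\cup\partial\Gamma$. By Fact \ref{fact:anosov}, $l_\gamma V_{\gamma^{-1}\xi}$ is then so close to $l_\gamma V_{\gamma^{-1}}=V^-$ that it contains no line of $O$. Since $\Lambda=\Ein$, this gives $\gamma l_\gamma^{-1}O\subset\pi^{-1}(\mathcal O(\gamma))$, and Lemma \ref{lem:ein} applies.
\end{proof}

We fix such an $R$. By hyperbolicity, if $\xi\in\mathcal O(\gamma)$, then any ray from $e$ to $\xi$ and any geodesic from $e$ to $\gamma$ stay at uniformly bounded distance up to time $|\gamma|$. In particular the shadows of the elements of a given length have bounded overlap, so that
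\begin{equation}\label{eq:bdd}
S_n(D\omega)\le S_n(\lambda)\le B\quad\text{for all }n,
\end{equation}
for some constant $B$. Let $\kappa$ be such that multiplication by a generator, on either side, changes $\theta$ by at most $\kappa$.

For $L>0$, say that $\gamma$ is \emph{$L$-conformal} if $\theta\le L$ at all the vertices of some geodesic from $e$ to $\gamma$. The second step shows that such elements are rare.

\begin{lemma}\label{lem:rare}
If $\theta$ is unbounded on $\Gamma$, the sum of $e^{-\lambda(\gamma)}$ over the $L$-conformal elements is finite for every $L$.
\end{lemma}

\begin{proof}
Since $\Gamma$ is a non-elementary hyperbolic group, there is $a>0$ with the following property \cite{AL}: for all $\gamma,g\in\Gamma$, some $s$ with $|s|\le a$ satisfies $|\gamma sg|\ge|\gamma|+|g|-a$.

Fix $g$, to be chosen below. To each $L$-conformal $\gamma$ we attach such an element $\hat\gamma:=\gamma sg$. We have $\mu_r(\hat\gamma)\le\mu_1(\gamma)+\mu_r(sg)$ and $\mu_1-\omega\le r\theta$. With \eqref{eq:add}, this gives
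\[
\theta(\hat\gamma)\ge\theta(g)-\kappa a-rL-M_{2a}.
\]
Choose a ray $c_\xi$ from $e$ to each $\xi\in\partial\Gamma$. The geodesics from $e$ to $\hat\gamma$ pass uniformly close to $\gamma$. So there is $R_1$, independent of $g$ and $\gamma$, such that for $\xi\in\mathcal O(\hat\gamma)$:
\begin{itemize}
\item up to time $|\gamma|$, the ray $c_\xi$ is $R_1$-close to any geodesic from $e$ to $\gamma$;
\item the point $c_\xi(|\hat\gamma|)$ is $R_1$-close to $\hat\gamma$.
\end{itemize}
We now choose $g$ so that $\theta(\hat\gamma)>L+2\kappa R_1$ for all $L$-conformal $\gamma$. Let $\tau(\xi)$ be the first integer $n$ with $\theta(c_\xi(n))>L+\kappa R_1$. For $\xi\in\mathcal O(\hat\gamma)$, the two properties above give
\[
|\gamma|<\tau(\xi)\le|\gamma|+|g|+a .
\]
Given $\xi$, this leaves at most $|g|+a$ values for $|\gamma|$, and $\gamma$ is $R_1$-close to $c_\xi(|\gamma|)$. So the shadows $\mathcal O(\hat\gamma)$ have bounded overlap. As $\lambda(\hat\gamma)-\lambda(\gamma)$ is bounded, Lemma \ref{lem:shadow} concludes.
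\end{proof}

The third step bounds the contribution of the other elements.

\begin{proof}[Proof of Proposition \ref{prop:conf}.$a$]
Fix $L>0$. List the elements $h$ with $\theta(h)>L$ by increasing length, and keep each one whose shadow is disjoint from the shadows already kept. Call $h_1,h_2,\dots$ the elements kept. By \eqref{eq:lo} and Lemma \ref{lem:shadow},
\begin{equation}\label{eq:small}
\sum_je^{-D\omega(h_j)}\le e^{-(p-2)L}\sum_je^{-\lambda(h_j)}\le c^{-1}e^{-(p-2)L}.
\end{equation}

Suppose that $\gamma$ is not $L$-conformal. A geodesic from $e$ to $\gamma$ has a vertex $h$ with $\theta(h)>L$. The shadow of $h$ meets that of some $h_j$ with $|h_j|\le|h|$. Hence this geodesic has a vertex $h'$ within distance $R_2$ of $h_j$, where $R_2$ does not depend on $L$. Writing $\gamma=h'\gamma'$, we get from \eqref{eq:add}
\[
e^{-D\omega(\gamma)}\le M e^{-D\omega(h_j)}e^{-D\omega(\gamma')},
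\]
with $M$ independent of $L$. We sum over $j$, over the boundedly many $h'$ near $h_j$, and over the $\gamma'$ of length $n-|h'|$. By \eqref{eq:bdd} and \eqref{eq:small}, the elements which are not $L$-conformal contribute at most $M'e^{-(p-2)L}$ to $S_n(D\omega)$, with $M'$ independent of $n$ and $L$.

The contribution of the $L$-conformal elements tends to $0$ by Lemma \ref{lem:rare}. Thus $\limsup S_n(D\omega)\le M'e^{-(p-2)L}$. Since $p\ge3$, we conclude by letting $L\to\infty$.
\end{proof}

\subsection{Groups with bounded $\theta$}

We still assume that $\Gamma\backslash X$ is compact.

\begin{lemma}\label{lem:iso}
No subgroup $\Gamma_0$ of finite index in $\Gamma$ preserves a nonzero totally isotropic subspace.
\end{lemma}

\begin{proof}
Let $I$ be such a subspace. Since $\Lambda=\Ein$, the maximum $j$ of $\dim(I\cap V_\xi)$ is positive. It is reached on a closed $\Gamma_0$-invariant subset of $\partial\Gamma$, hence everywhere by minimality. So $\PP(I)$ is a fiber bundle over $\partial\Gamma\simeq S^{p-1}$ with fiber $\PP(\R^j)$. As $\dim I\le r\le p$, this forces $j=1$ and $\PP(\R^p)\simeq S^{p-1}$, which is false for $p\ge3$.
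\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conf}.$b$]
Let $G'$ be the identity component of the Zariski closure of $\Gamma$, and $\Gamma_0:=\Gamma\cap G'$.

\emph{The group $G'$ is reductive with compact center.} Suppose that its unipotent radical is nontrivial, and let $F$ be the space of its fixed vectors. The radical fixes a nonzero vector of the invariant subspace $F^\perp\neq0$. So $F\cap F^\perp$ contradicts Lemma \ref{lem:iso}. If the center were not compact, it would contain an element with a real eigenvalue larger than $1$. The eigenspace would again contradict Lemma \ref{lem:iso}.

\emph{The quotient is standard.} Since $\theta$ is bounded, for each $\gamma\in\Gamma$ the logarithms of the moduli of the eigenvalues are $t$ and $-t$, each with multiplicity $r$, and $0$. The elements of $\aaa$ with such eigenvalues form a finite union of lines. The group $[\Gamma_0,\Gamma_0]$ is Zariski dense in the semisimple group $[G',G']$, so its limit cone has nonempty interior, by Benoist's theorem \cite{Be97}. Hence $G'$, which is not compact, has real rank one. A Cartan subspace of $G'$ is spanned by an element $Y_0$ conjugate in $O(b)$ to $(1,\dots,1)$.

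Thus $\mu_r$ is a proper function on $G'$. As $u$ does not vanish on $X$, the group $G'$ acts properly on $X$. Since $\Gamma_0\backslash X$ is compact, $\Gamma_0$ is a uniform lattice in $G'$.

\emph{The signature.} The positive eigenvalues of $\ad Y_0$ belong to $\{1,2\}$. Let $\n_1,\n_2$ be the corresponding eigenspaces in the noncompact simple ideal of $\g'$. The boundary of the lattice $\Gamma_0$ has dimension $\dim\n_1+\dim\n_2$, and its exponent is $\delta(\omega)=\dim\n_1+2\dim\n_2$. The first number is $p-1$. The second is $D$, by \eqref{eq:lo}, Theorem \ref{thm:X}.$a$ and Proposition \ref{prop:div2}. Therefore
\[
\dim\n_1=p-r,\qquad\dim\n_2=q .
\]
If $p>r$, these are the root multiplicities of a simple algebra of rank one, so $(p-r,q)$ is $(2k,1)$, $(4k,3)$ or $(8,7)$. In the last case the algebra is of type $F_4$ and acts nontrivially on $\R^{24}$. This is impossible, because its smallest nontrivial representation has dimension $26$. The first two cases are in \eqref{list}.

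If $p=r$, each $A_\xi$ lies in $O(p)$. The inverse of the homeomorphism \eqref{eq:slice} gives a continuous section of $O(p)\to S^{p-1}$. So $S^{p-1}$ is parallelizable, and $p=4$ or $8$ by the theorem of Bott--Milnor and Kervaire \cite{BoM}. Both cases are in \eqref{list}.
\end{proof}

\section{Application}\label{sec:appl}

With Lemma \ref{lem:temp}, our bounds give temperedness results which require neither finite generation, nor sharpness, nor Zariski density.

\subsection{Pseudo-hyperbolic spaces}

\begin{theorem}\label{thm:tempX}
Let $p\geq1$, $q\ge2$ and $(p,q)\ne(4,2)$. For every discrete subgroup $\Gamma$ of $G=SO_0(p,q+1)$ acting properly on $\HH^{p,q}$, the representation $L^2(\Gamma\backslash G)$ is tempered.
\end{theorem}

\begin{proof}
If $p\le q$, then $\Gamma$ is finite \cite{Wo}. If $(p,q)=(3,2)$, it is virtually abelian \cite{Be96}. In both cases $\Gamma$ is amenable, and the conclusion holds.

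In the remaining cases $p>q$ and $(q-1)(p-3)\ge2$. One has $\rho(Y)=\sum_{i\le r}\frac{p+r-2i}2\,|y_i|$ on $\aaa^+$. So the coefficients of $y_1,\dots,y_q$ in $\rho-\lambda$ are nonnegative, and
\[
(\rho-\lambda)(Y)\ge\Big(\frac{r(p-1)}2-D\Big)|y_r|=\frac{(q-1)(p-3)-2}{2}\,|y_r|\ge0 .
\]
Apply Theorem \ref{thm:X}.$a$ and Lemma \ref{lem:temp}.
\end{proof}

\begin{example}
The assumption $q\ge2$ is needed. A torsion-free uniform lattice of $SU(n,1)$ acts properly on $\HH^{2n,1}$ and has $\psi_\Gamma(1,1)=2n$, whereas $\rho(1,1)=2n-1$. By \cite{LWW}, $L^2(\Gamma\backslash G)$ is not tempered.
\end{example}

Our bound does not decide the signature $(4,2)$, nor the signatures $(p,1)$ with $p\ge3$ odd.

\subsection{Subgroups normalized by $\aaa$}

When $\aaa$ normalizes $\h$, one has $\h_Z=\h$ for all $Z$, and Theorem \ref{thm:GH} with $T=0$ reads as follows.

\begin{cor}
Let $H$ be a unimodular closed subgroup whose Lie algebra is normalized by $\aaa$. Every discrete subgroup $\Gamma$ acting properly on $G/H$ satisfies
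\[
\psi_\Gamma(Y)\le\min_{w\in W}\rho_{\g/\h}(-wY)\quad\text{for all }Y\in\aaa .
\]
\end{cor}

\begin{example}
Let $G/H=SL(n,\R)/SL(m,\R)$. Bounding the minimum by the average over $W$, we get
\[
\psi_\Gamma\le\Big(1-\frac{m(m-1)}{n(n-1)}\Big)\,2\rho\quad\text{on }\aaa^+ .
\]
So $L^2(\Gamma\backslash G)$ is tempered for every discontinuous group as soon as $2m(m-1)\ge n(n-1)$. For $(n,m)=(4,3)$, the bound is reached at $Y=(1,1,-1,-1)$ by the lattices of $SL(2,\mathbb C)$.
\end{example}

\end{document}
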